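\documentclass[10pt,twoside]{article}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\renewcommand{\phi}{\varphi}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Ztwo}{{\mathrm{Z}_2}}
\newcommand{\PRA}{{\mathrm{PRA}}}
\newcommand{\ZFC}{{\mathrm{ZFC}}}
\newcommand{\CA}[1]{\Pi^1_{#1}\mbox{-}\mathrm{CA}_0}
\newcommand{\Int}{\mathrm{I}}
\newcommand{\Lrg}{\mathrm{L}}
\newcommand{\Vct}{\mathrm{V}}
\newcommand{\word}{\operatorname{word}}
\newcommand{\Str}{\mathfrak{A}}
\newcommand{\qed}{\mbox{ }\hfill $\Box$\vspace{2ex}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rmk}[theo]{Remark}

\begin{document}

\title{A Ramsey-type theorem of the strength of\\ full second order arithmetic}
\author{Claude}
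\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every sufficiently long transitive colouring of pairs contains three consecutive intervals of equal length such that omitting the first
leaves a lexicographically at least as large colouring as omitting the last. We prove this statement and show that it is equivalent, over
primitive recursive arithmetic, to the $1$-consistency of full second order arithmetic.
\end{abstract}

\section{Introduction}

Let $[N]:=\{1,\ldots,N\}$. An {\it $n$-colouring} of $[N]$ assigns a colour $c(x,y)\in\{0,\ldots,n\}$ to each pair $x<y$. We call it
{\it transitive} if
\[c(x,z)\ge\min\{c(x,y),c(y,z)\}\quad\mbox{ whenever }x<y<z,\]
that is, if for each $j$ the pairs of colour at least $j$ form a partial order. For example, any sequence $v_1,\ldots,v_N\in\N^n$ has a
transitive colouring, in which $c(x,y)$ is the largest $j\le n$ such that the first $j$ coordinates all increase strictly from $v_x$ to $v_y$.
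For $H=\{h_1<\ldots<h_l\}\subseteq[N]$ we let each point look back at the earlier ones, nearest first, and obtain
\[\word(H):=c(h_1,h_2),\;\;c(h_2,h_3),\,c(h_1,h_3),\;\;c(h_3,h_4),\,c(h_2,h_4),\,c(h_1,h_4),\;\ldots\]
Words are compared lexicographically. The subject of this article is the following principle.

\begin{quote}
{\it For every $n$ there is $N$ such that for every transitive $n$-colouring of $[N]$ some initial segment of $[N]$ splits into intervals
$G<I<J<K$, with $G$ possibly empty and $|I|=|J|=|K|>0$, such that}
\begin{equation}\label{principle}\word(G\cup J\cup K)\;\ge\;\word(G\cup I\cup J).\end{equation}
\end{quote}

We show in Theorem \ref{maintheo} that this principle is true, and that over primitive recursive arithmetic $\PRA$ it is equivalent to the
$1$-consistency of full second order arithmetic $\Ztwo$. Here $1$-consistency means that all provable $\Sigma_1$-sentences are true.
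In particular, the principle is not provable in $\Ztwo$.

The theorem covers the following variants. Each asserts the existence of a suitable $N$.
\begin{itemize}
\item $\Int(n,k)$, for $k\ge2$: every transitive $n$-colouring of $[N]$ has an initial segment $D$ that ends in $k+1$ consecutive
intervals $I_0<\ldots<I_k$ of equal positive length such that $\word(D\setminus I_0)\ge\word(D\setminus I_k)$.
The above principle is $\forall n\,\Int(n,2)$.
\item $\Vct(n)$: the conclusion (\ref{principle}) can be met for the colouring of any sequence of $N$ vectors in $\N^n$.
\item $\Lrg(n)$: for every transitive $n$-colouring of $[N]$ there is $H\subseteq[N]$ with $|H|=2a$ and $\word(H)\ge\word([2a])$,
where $a$ is the least positive integer not in $H$.
\end{itemize}
We will also see that $\forall k\,\Int(2,k)$, a statement about three colours, is already unprovable in $\CA{1}$, and that each further colour
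takes us past one more level of comprehension.

Our starting point is Wilken's Goodstein theorem for $\CA{1}$ \cite{Wilken}. It rests on {\it quotients} of an ordinal notation system, which consist of
the terms whose iteration counts stay below a fixed base. A quotient has only finitely many countable terms below any given one, and the
slow-growing hierarchy counts them. By work of Girard \cite{Girard} and Wainer \cite{Wainer}, that hierarchy catches up with the fast-growing
one at the ordinal of $\CA{1}$. This suggests that for strong theories the {\it finiteness} of the quotients is already a source of independence.
Principle (\ref{principle}) is such a finiteness statement, freed from any notation system. Lexicographic maximality takes the place of normal form,
and the absence of three equal blocks takes the place of the bound on iteration.

In Section \ref{algebrasec} we introduce a copying operation on colourings, a variant of expansion in the Bashicu matrix system, see \cite{Hunter}.
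We show that any long run of copying steps yields a long counterexample to (\ref{principle}). In Section \ref{periodicitysec} we prove the principle,
using relations modelled on Carlson's patterns of resemblance \cite{Carlson}. In Section \ref{processsec} we turn a $\Ztwo$-proof of a false
$\Sigma_1$-sentence into an endless run of copying steps. No ordinal analysis is presupposed.

\section{Algebra of colourings}\label{algebrasec}

\subsection{Preliminaries}

From now on all colourings are transitive $n$-colourings of some $[N]$ or of the positive integers. Colourings are compared via their words,
a proper prefix being smaller than the whole word. {\it Column} $y$ is the part $c(y-1,y),\ldots,c(1,y)$ of the word.

A {\it map} into $c$ is a strictly increasing function $e$ from an initial segment of the positive integers into the domain of $c$. We set $e0:=0$
and $c_e(x,y):=c(ex,ey)$. The map $e$ {\it dominates} if $c_e$ is at least as large as the restriction of $c$ to the domain of $e$.
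For $1\le a<b$ the {\it shift} $\si_{ab}$ is given by
\[\si_{ab}\,x:=\left\{\begin{array}{cl}x&\mbox{ if }x<a\\ x+b-a&\mbox{ if }x\ge a.\end{array}\right.\]
Its restriction to $[a+k(b-a)-1]$ is called a {\it $k$-shift}. Thus $\Int(n,k)$ asks for a dominating $k$-shift, and $\Lrg(n)$ asks for a dominating map
with domain $[2a]$ whose least moved point is $a$.

For $x<y$ and $j\le n$ we write
\[x<_jy\;:\Leftrightarrow\;c(x,y)\ge j,\qquad x\sqsubset_jy\;:\Leftrightarrow\;\forall i\le j\:\forall w\:(w<_ix\Rightarrow w<_iy).\]
Both relations are $<$ for $j=0$, and $x<_jy$ implies $x\sqsubset_jy$ by transitivity. We write $x\le_jy$ if $x<_jy$ or $x=y$.

\begin{defi} A colouring is {\it greedy} if for all $x<y<z$ with $c(x,z)>c(x,y)$ there is $w\in(x,y)$ with $c(w,z)<c(w,y)$.
In other words, replacing $y$ by a later point never increases column $y$.
\end{defi}

\begin{lem}\label{greedylem} In a greedy colouring, if $x<y\sqsubset_jz$ and $x<_iz$ where $i\le j+1$, then $x<_iy$.
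\end{lem}
{\bf Proof.} We use induction on $y$. Suppose that $c(x,y)<i$. Then there is $w\in(x,y)$ with $c(w,z)<c(w,y)$. Since $y\sqsubset_jz$, we have
$c(w,z)\ge\min\{c(w,y),j\}$. Hence $c(w,z)\ge j$ and $c(w,y)\ge j+1$. The i.h.\ for $w$ gives $x<_iw$, so $x<_iy$ by transitivity, a contradiction.
\qed

\begin{lem}\label{vectorlem} Every finite greedy colouring is the colouring of a sequence in $\N^n$.
\end{lem}
{\bf Proof.} Let $1\le j\le n$. By Lemma \ref{greedylem} the points $x\le_jy$ form a $<_j$-chain. Let $s(y)$ list them in increasing order.
Say that $x$ precedes $y$ if $s(x)$ is a proper prefix of $s(y)$, or if $s(x)$ has the {\it larger} entry at the first difference. Let the $j$-th coordinate
of $v_x$ be the rank of $x$ in this linear order.

It suffices to show that, for $x<_{j-1}y$, the point $x$ precedes $y$ if and only if $x<_jy$. If $x<_jy$, then $s(x)$ is a proper prefix of $s(y)$.
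Otherwise, by Lemma \ref{greedylem}, the entries of $s(y)$ below $x$ form a proper prefix of $s(x)$. The next entry is at most $x$ in $s(x)$ and
greater than $x$ in $s(y)$. So $y$ precedes $x$.
\qed

\subsection{Diagrams and expansion}

\begin{defi} A {\it diagram} $P$ of length $|P|=b\ge1$ consists of functions $p_1,\ldots,p_n:[b]\to\N$ such that $p_j(y)<y$ and
$A_{j+1}(y)\subseteq A_j(y)$. Here $A_j(y)$, the set of {\it $j$-ancestors} of $y$, consists of the values $p_j(y),p_j(p_j(y)),\ldots$ before $0$ is reached.
The colouring of $P$ is determined by $x<_jy\Leftrightarrow x\in A_j(y)$ for $j\ge1$.
We call $P$ {\it connected} if $1<_1y$ for all $y>1$.
\end{defi}

Diagrams are compared via their colourings. Note that each $A_j(y)$ is a $<_j$-chain.

\begin{defi}\label{expansiondefi} Let $|P|=b$, $m\ge1$, $1<a<_mb$, and $\si:=\si_{ab}$. The {\it expansion} of $P$ at $(a,m)$ has length $2b-a-1$ and is given by
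\[p'_j(y):=p_j(y)\;\mbox{ for }y<b,\qquad
p'_j(b):=\left\{\begin{array}{cl}p_j(b)&\mbox{ if }j<m\\ p_j(a)&\mbox{ if }j\ge m,\end{array}\right.\qquad
p'_j(\si y):=\si p_j(y)\;\mbox{ for }a<y<b.\]
We write $P\to P'$ if $P'$ is an expansion or a non-empty proper initial segment of $P$.
\end{defi}

Expansion replaces the last point by a second copy of the block $[a,b)$. Following the functions $p'_j$ we find, for $y\in[a,b)$,
\begin{equation}\label{ancestoreq}
A'_j(\si y)=\left\{\begin{array}{cl}\si A_j(y)\,\cup\,(A_j(b)\cap[a,b))&\mbox{ if }j<m\mbox{ and }a\le_jy\\[1mm]
\si A_j(y)&\mbox{ otherwise.}\end{array}\right.
\end{equation}

\begin{lem}\label{steplem} If $P\to P'$, then $P'$ is a diagram with $P'<P$ and $|P'|<2|P|$. No colour of $P'$ exceeds all colours of $P$, and $P'$ is connected if $P$ is.
\end{lem}
{\bf Proof.} This is clear for initial segments. An expansion leaves the columns before $b$ unchanged and replaces $c(x,b)$ by $\min\{c(x,b),m-1\}$ for $x\in[a,b)$.
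This is a strict decrease at $x=a$, so $P'<P$. The other claims follow from (\ref{ancestoreq}).
\qed

\subsection{Restricted iteration}

We need diagrams that exceed all their subcolourings. In order to carry this property through expansions we strengthen it, taking into account the points that a map skips.
For $t<y$ let $p_j(y\,|\,t)$ be the largest $j$-ancestor of $y$ that is at most $t$, or $0$ if there is none. We write $p(y\,|\,t)$ and $p(y)$ for the
corresponding vectors, indexed by $j=1,\ldots,n$ and ordered lexicographically. Maps act on vectors componentwise.

\begin{defi} A map $e$ into a diagram $P$ is
\[\mbox{{\it exact at} }u\mbox{ if }\;p(eu\,|\,e(u-1))=e\,p(u),\qquad\mbox{{\it low at} }u\mbox{ if }\;p(eu\,|\,e(u-1))<e\,p(u).\]
It is {\it exact} if it is exact at each point of its domain. $P$ is {\it reduced} if every map into $P$ is either exact or low at the first point where it is not exact.
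$P$ is {\it $k$-free} if no $k$-shift into $P$ is exact.
\end{defi}

The reduced $k$-free diagrams play the part of the quotients in \cite{Wilken}.

\begin{lem}\label{reducedlem} Let $P$ be reduced and $e$ a map into $P$ with domain $[l]$. Then $c_e\le c\restriction[l]$, with equality if and only if $e$ is exact.
\end{lem}
{\bf Proof.} Suppose that $c_e$ and $c$ agree before column $u$ and that $p_j(eu\,|\,e(u-1))=e\,p_j(u)$. For $x<u$ we then have
\[ex<_jeu\;\Leftrightarrow\;ex\le_je\,p_j(u)\;\Leftrightarrow\;x\le_jp_j(u)\;\Leftrightarrow\;x<_ju.\]
So the columns agree as long as $e$ is exact. Let $u$ be the first point where $e$ is not exact, let $j$ be the first component that differs, and let $x:=p_j(u)$.
As $e$ is low at $u$, we have $x>0$, and neither $ex$ nor any $ew$ with $x<w<u$ is a $j$-ancestor of $eu$. No such $w$ is a $j$-ancestor of $u$ either.
The above equivalence holds at all levels below $j$. Hence $c_e(w,u)=c(w,u)$ for $x<w<u$, while $c_e(x,u)<j\le c(x,u)$.
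\qed

\begin{lem}\label{preservationlem} Let $k\ge2$ and $P\to P'$. If $P$ is reduced and $k$-free, then so is $P'$.
\end{lem}
{\bf Proof.} We may assume that $P'$ is an expansion, with notation as in Definition \ref{expansiondefi}. Let $e$ be a map into $P'$ with domain $[u]$
that is exact before $u$. We show that $e$ is exact or low at $u$, and that it is not an exact $k$-shift. If $eu<b$, then $e$ is a map into $P$ and we are done.
Otherwise let $w$ be least such that $ew\ge b$. Then $w\le b$. Set $t:=e(w-1)$ and write $ew=\si y$ where $y\in[a,b)$.

By (\ref{ancestoreq}), for all $x<z<b$,
\begin{equation}\label{shifteq}p'(\si z\,|\,\si x)=\si\,p(z\,|\,x).\end{equation}
Indeed, the additional ancestors in (\ref{ancestoreq}) lie in $[a,b)$. If $x<a$ they are too large to count. If $x\ge a$ and they are present, then $\si a=b$ is a
larger ancestor that counts.
\\[2mm]
{\bf Case 1:} $t<a$. Then $e=\si\bar e$ for a map $\bar e$ into $P$ with values below $b$, so $u<b$. By (\ref{shifteq}), $e$ is exact, or low, precisely where $\bar e$ is.
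Suppose that $e$ is an exact $k$-shift, a restriction of $\si_{a'b'}$. Then $[a,b)\subseteq[a',b')$. The inclusion is proper, since $P'$ is too short for the $k$-shift
belonging to $\si_{ab}$. Thus $\bar e$ is a restriction of a shift at $a'$ by a smaller positive distance. It restricts to an exact $k$-shift into $P$, which is impossible.
\\[2mm]
{\bf Case 2:} $t\ge a$ and $w<b$. The map that agrees with $e$ before $w$ and sends $w$ to $b$ is a map into $P$ that is exact before $w$. Hence $p(b\,|\,t)\le e\,p(w)$.
Let $j\ge1$ be least such that $j=m$ or $a\not\le_jy$. By (\ref{ancestoreq}) the vectors $p'(\si y\,|\,t)$ and $p(b\,|\,t)$ agree before component $j$, and
\[p'_j(\si y\,|\,t)<a\le p_j(b\,|\,t).\]
So $e$ is low at $w$, and $u=w$.
\\[2mm]
{\bf Case 3:} $w=b$. Then $e$ is the identity below $b$, and $e\si=\si\bar e$ for a map $\bar e$ into $P$ that is the identity below $a$ and sends $a$ to $y$.
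For $x>a$ equation (\ref{shifteq}) shows that $e$ is exact, or low, at $\si x$ precisely if $\bar e$ is so at $x$.

It remains to compare $e$ at $b$ with $\bar e$ at $a$. If $a\not\le_jy$ for some $j<m$, then $p'(\si y\,|\,b-1)$ first differs from $p'(b)$ at the least such $j$,
where it is below $a$. So $e$ is low at $b$, and $u=b$. Otherwise both comparisons give equality in the components $j<m$, and for $j\ge m$ both compare
$p_j(y\,|\,a-1)$ with $p_j(a)$. So $e$ behaves at $b$ as $\bar e$ does at $a$. Since $P$ is reduced, $e$ is exact or low at $u$. If $e$ were an exact $k$-shift,
then so would be $\bar e$.
\qed

\begin{rmk}\label{startrmk} We will start from two kinds of connected diagrams of length $L\ge2$.
\begin{enumerate}
\item The {\it chain} has $p_j(y)=y-1$ for all $j\le n$. Every map into it is exact, so it is reduced. It is $L$-free for lack of room.
\item For $L<M\le n+2$ the {\it staircase} $E_M$ has $p_j(y)=y-1$ if $j\le M-y$, and $p_j(y)=0$ otherwise. Its colouring is $c(x,y)=M-y$.
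A map is always exact at $1$. At $u\ge2$ it is exact if $eu=u$ and low otherwise. So $E_M$ is reduced and $2$-free.
\end{enumerate}
\end{rmk}

\subsection{Concatenation}

The {\it concatenation} of diagrams $P_0,\ldots,P_r$ is the colouring obtained by placing them one after another, with colour $0$ between different blocks.
Block $i$ occupies the interval $(t_i,t_{i+1}]$, where $t_i:=|P_0|+\ldots+|P_{i-1}|$.

\begin{lem}\label{concatlem} Let $P_0>\ldots>P_r$ be connected reduced diagrams, and let $c$ be their concatenation.
\begin{enumerate}
\item Let $e$ be a dominating map with domain $[l]$ whose least moved point lies in block $i$. Then $l<t_{i+1}$, the interval $(t_i,l]$ is mapped into a single block,
and $c_e=c\restriction[l]$.
\item The colouring $c$ is greedy.
\item If all $P_i$ are $k$-free, where $k\ge2$, then no $k$-shift into $c$ dominates.
\end{enumerate}
\end{lem}
{\bf Proof.}
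\\[2mm]
{\bf Ad 1.} Let $i'\ge i$ be the block of $e(t_i+1)$, and let $l'\le\min\{l,t_{i+1}\}$ be maximal such that $el'$ lies in block $i'$. Let $Q$ be the colouring induced on the
image of $(t_i,l']$. By Lemma \ref{reducedlem} we have $Q\le P_{i'}\le P_i$. Moreover $Q\ne P_i$: either $P_{i'}<P_i$, or $i'=i$ and $Q$ is shorter than $P_i$, as $e$ moves
a point of block $i$. On the pairs from $[l']$ that meet $[t_i]$ the colourings $c_e$ and $c$ agree. Since $e$ dominates, $Q$ must therefore be a proper prefix of $P_i$.
If $l'<l$, then column $l'+1$ of $c_e$ consists of zeros, while that of $c$ does not, as $P_i$ is connected. This contradicts domination, so $l=l'$.
\\[2mm]
{\bf Ad 2.} By part 1 no map yields a strict increase.
\\[2mm]
{\bf Ad 3.} Suppose that the $k$-shift belonging to $\si_{ab}$ dominates, with $a$ in block $i$. Its domain contains $b$, so by part 1 the point $b=\si_{ab}\,a$ lies in
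block $i$ as well. By part 1 and Lemma \ref{reducedlem} we obtain an exact $k$-shift into $P_i$, a contradiction.
\qed

\begin{cor}\label{runcor} The following is provable in $\PRA$.
\begin{enumerate}
\item If $\Int(n,L)$ holds, there is a bound on the length of the runs $P_0\to P_1\to\ldots$ that start from the chain of length $L$ and colour $n$.
\item If $\Vct(M)$ or $\Lrg(M)$ holds, there is a bound on the length of the runs $P_1\to P_2\to\ldots$ that start from a staircase $E_M$.
\end{enumerate}
\end{cor}
{\bf Proof.} In each case we show that the concatenation $c$ of a run, and hence each initial segment of $c$, lacks the configuration in question.
For part 1 this follows from Lemmas \ref{steplem}, \ref{preservationlem}, and \ref{concatlem} and Remark \ref{startrmk}.

For part 2 let $n:=M$, and put the staircase $P_0:=E_{M+1}$ of the same length in front of the run. As before, no $2$-shift into $c$ dominates. Since $c$ is greedy, it
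comes from a sequence of vectors by Lemma \ref{vectorlem}. This settles the case of $\Vct(M)$.

Now let $e$ be a dominating map with domain $[2a]$ and least moved point $a$, where $a$ lies in block $i$. From $|P_1|=|P_0|$ and $|P_{i+1}|<2|P_i|$ we obtain
$|P_i|\le t_i$ for all $i\ge1$. So $i\ge1$ would give $2a>2t_i\ge t_{i+1}$, contrary to Lemma \ref{concatlem}. Thus $i=0$, and $e$ maps $[2a]$ into a single block,
preserving colours. The colour $c(1,2)=M-1$ occurs only in block $0$. Hence $e$ is an exact map into $E_{M+1}$, and it is the identity by Remark \ref{startrmk},
a contradiction.
\qed

\section{Periodicity theorem}\label{periodicitysec}

We now prove an infinite form of our principles. In this section $n$ is a fixed numeral, and we argue in $\ZFC^-$, set theory without the power set axiom.
The following relations are a positive variant of Carlson's relations of elementarity \cite{Carlson}. The idea of representing ancestors by reflecting ordinals and
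minimizing the largest ordinal used is taken from Hunter \cite{Hunter}. To treat arbitrary transitive colourings we will represent each point by two ordinals.

\begin{defi}\label{precdefi} For ordinals $\al<\be$ and $j\le n+1$ we define $\al\prec_j\be$ by recursion on $\be$ and side recursion on $j$. The relation $\prec_0$ is $<$.
We let $\al\prec_{j+1}\be$ if $\al\prec_j\be$ and for every finite $F\subseteq\be$ there is a strictly increasing $r:F\to\al$ that fixes $F\cap\al$ pointwise and satisfies
\[\xi\prec_i\eta\Rightarrow r\xi\prec_ir\eta\quad(i\le n+1),\qquad\xi\prec_i\be\Rightarrow r\xi\prec_i\al\quad(i\le j)\]
for all $\xi,\eta\in F$. The same clauses define $\al\prec_j\infty$, where $\infty$ stands for the class of all ordinals.
\end{defi}

\begin{lem}\label{preclem} The following hold, where in parts 1 and 2 the largest element may be $\infty$.
\begin{enumerate}
\item Each $\prec_j$ is transitive.
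\item If $\al<\ga\prec_j\be$ and $\al\prec_{j+1}\be$, then $\al\prec_{j+1}\ga$.
\item There are ordinals $\al_1\prec_{n+1}\al_2\prec_{n+1}\al_3$.
\end{enumerate}
\end{lem}
{\bf Proof.} Parts 1 and 2 follow by induction on $j$. For part 1 we compose the two functions $r$. For part 2, the function provided by $\al\prec_{j+1}\be$ for
$F\subseteq\ga$ also serves for $\ga$, since $\xi\prec_i\ga$ implies $\xi\prec_i\be$ for $i\le j$.

For part 3 we define closed unbounded classes $K_j$ of ordinals $\al\prec_j\infty$, starting with the class $K_0$ of limit ordinals. Suppose that $K_j$ is given.
The type of a finite set of ordinals records its size, the relations $\prec_i$ among its members, and which members are $\prec_i\infty$ for $i\le j$.
For each finite $F_0$ and each type of a finite end extension of $F_0$, take the least strict upper bound of an end extension of that type. Let $K_{j+1}$ consist of
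those members of $K_j$ that are closed under this operation. If $\al\in K_{j+1}$ and $F$ is finite, then $F\cap\al$ has an end extension below $\al$ of the same type as $F$.
This defines $r$. If $\xi\prec_i\infty$ where $i\le j$, then $r\xi\prec_i\infty$ and $\al\prec_i\infty$, so $r\xi\prec_i\al$ by part 2. Thus $\al\prec_{j+1}\infty$.
By part 2 any three members of $K_{n+1}$ are as required.
\qed

\begin{theo}\label{periodicitytheo} For every transitive $n$-colouring of the positive integers some shift $\si_{ab}$ dominates.
\end{theo}
{\bf Proof.} Assume that $c_\si<c$ for all shifts $\si$. Then $c$ is greedy. We will find a shift with $c_\si=c$.

Suppose that ordinals $1^-<1^+<\ldots<(y-1)^-<(y-1)^+$ are given. We say that an ordinal $\be$ {\it fits $y$ up to $j$} if for all $x<y$ and $i\le j$
\[x<_iy\Rightarrow x^+\prec_i\be\qquad\mbox{ and }\qquad x\sqsubset_iy\Rightarrow x^-\prec_i\be.\]
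A {\it realization} of $[l]$ is a sequence $1^-<1^+<\ldots<l^-<l^+$ such that, for all $y\le l$, we have $y^-\prec_{n+1}y^+$ and $y^-$ fits $y$ up to $n$.
An ordinal $\be$ is {\it excessive} if there are $a<b$ and a realization of $[b-1]$ such that, for $m:=c(a,b)$,
\[\be\mbox{ fits }b\mbox{ up to }m\qquad\mbox{ and }\qquad a^+\prec_{m+1}\be.\]
Part 3 of Lemma \ref{preclem} provides an excessive ordinal, with $a=1$ and $b=2$. Let $\be$ be the least excessive ordinal. Fix witnesses $a,b,m$ and a realization,
and let $\si:=\si_{ab}$.
\\[2mm]
{\bf Step 1.} We show that
\begin{equation}\label{gapeq}a<y\sqsubset_ib\;\Rightarrow\;i\le m.\end{equation}
Otherwise $a<y\sqsubset_{m+1}b$. Then $c(a,y)\le m$, as $c(a,b)=m$. Also $y^-\prec_m\be$, so $a^+\prec_{m+1}y^-$ by part 2 of Lemma \ref{preclem}.
Thus $y^-<\be$ is excessive, a contradiction.
\\[2mm]
{\bf Step 2.} We construct a periodic sequence of ordinals below $\be$. Let $G$ and $B$ be the sets of ordinals assigned to $[1,a)$ and to $[a,b)$, respectively.
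For finite $F\subseteq a^-$ we apply Definition \ref{precdefi} to $F\cup B$ twice, first for $a^+\prec_{m+1}\be$ and then for $a^-\prec_{n+1}a^+$. The first application
fixes $a^-$. The composition $r:F\cup B\to a^-$ is strictly increasing, fixes $F$, preserves all $\prec_i$, and satisfies
\begin{equation}\label{copyeq}r(a^-)\prec_na^-,\qquad\xi\prec_i\be\Rightarrow r\xi\prec_ia^-\quad(i\le m).\end{equation}
Recursively, let $r_l$ be such a function for $F=G\cup B_0\cup\ldots\cup B_{l-1}$, and let $B_l:=r_lB$. For $k<l$ the function $r_l$ fixes $G\cup B_k$ and sends $a^-$
to $\min B_l$. So (\ref{copyeq}) remains true for $r_k$ and $\xi\in G\cup B$ when $a^-$ is replaced by $\min B_l$ on the right-hand sides.

By Ramsey's theorem we pass to an infinite subsequence of the $B_l$ in which the relations $\prec_i$ on $G\cup B_k\cup B_l$ do not depend on $k<l$.
From now on $1^-<1^+<2^-<2^+<\ldots$ enumerates $G\cup B_0\cup B_1\cup\ldots$ for this subsequence. These ordinals lie below $\be$ and have the following properties.
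\begin{itemize}
\item[(i)] They realize $[b-1]$, and $y^-\prec_{n+1}y^+$ for all $y$.
\item[(ii)] $b^-$ fits $b$ up to $m$, and $a^-\prec_nb^-$.
\item[(iii)] The function $x^\pm\mapsto(\si x)^\pm$ preserves all $\prec_i$.
\end{itemize}
{\bf Step 3.} We show by induction on $z\ge b$, writing $z=\si u$, that our ordinals realize $[z]$ and that $c_\si$ and $c$ have the same column $u$.
The columns before $a$ agree trivially, so this will complete the proof. By side induction on $j\le n$ we show:
\begin{itemize}
\item[(A)] $x<_iu\Leftrightarrow\si x<_iz$ for all $x<u$ and $i\le j$.
\item[(B)] $z^-$ fits $z$ up to $j$.
\end{itemize}
Both claims are trivial for $j=0$, so let $j\ge1$. Since $z^-$ fits $z$ up to $j-1$ and is not excessive,
\begin{equation}\label{noexcesseq}x^+\prec_iz^-\;\Rightarrow\;x<_iz\qquad(i\le j).\end{equation}
{\bf Ad (A).} If $x<_ju$, then $x^+\prec_ju^-$, since $u<z$. Hence $\si x<_jz$ by (iii) and (\ref{noexcesseq}).

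Conversely, suppose that $\si x<_jz$ but $c(x,u)<j$. Since $c_\si<c$ and the columns before $u$ agree, there is $w\in(x,u)$ with $c(\si w,z)<c(w,u)$.
By the direction already shown, $c(\si w,z)\ge\min\{c(w,u),j\}$. So $\si w<_jz$ and $w<_ju$. Lemma \ref{greedylem} gives $\si x<_j\si w$, hence $x<_jw<_ju$,
a contradiction.
\\[2mm]
{\bf Ad (B).} We check the two implications at level $j$ for each $y<z$. First let $y\notin[a,b)$, say $y=\si x$. By (A) and the agreement of the earlier columns,
$y<_jz$ implies $x<_ju$, and $y\sqsubset_jz$ implies $x\sqsubset_ju$. Since $u^-$ fits $u$ up to $n$, the claim follows from (iii).

For the remaining points we observe that, for $i\le j$,
\begin{equation}\label{frontleq}a\sqsubset_iz\;\Rightarrow\;z=b\;\mbox{ or }\;(b^-\prec_iz^-\mbox{ and }b\sqsubset_iz).\end{equation}
Indeed, if $z>b$, then (A) gives $a\sqsubset_iu$. Hence $a^-\prec_iu^-$, and $b^-\prec_iz^-$ by (iii). If now $w<_lb$ with $l\le i$, then $w^+\prec_lb^-\prec_lz^-$,
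so $w<_lz$ by (\ref{noexcesseq}). This proves (\ref{frontleq}). Together with Lemma \ref{greedylem} it yields, for $i\le j$,
\begin{equation}\label{transfereq}a\sqsubset_iz,\;\;w<b,\;\;w<_lz,\;\;l\le i+1\quad\Rightarrow\quad w<_lb.\end{equation}

Now let $y\in[a,b)$. We may assume that $y\sqsubset_jz$, as this follows from $y<_jz$. We claim that $a\sqsubset_jz$. If not, then $y>a$ and $i:=c(a,y)<j$.
We have $a<_iz$, hence $a\sqsubset_iz$. Since $y\sqsubset_{i+1}z$, (\ref{transfereq}) gives $y\sqsubset_{i+1}b$. By (\ref{gapeq}) we obtain $i+1\le m$, that is, $a<_{i+1}b$.
Then $a<_{i+1}y$ by Lemma \ref{greedylem}, contradicting the choice of $i$.

So $a\sqsubset_jz$. By (\ref{transfereq}) we have $y\sqsubset_jb$, and also $y<_jb$ in case $y<_jz$. If $y>a$, then $j\le m$ by (\ref{gapeq}). If $y=a$ and $y<_jb$,
then again $j\le m$. Thus (ii) gives $y^-\prec_jb^-$ in all cases, and $y^+\prec_jb^-$ in case $y<_jz$. By (\ref{frontleq}) and transitivity the same holds with $z^-$
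in place of $b^-$.
\qed

In particular, an infinite colouring that is not increased by deleting any finite interval is invariant under one such deletion.

\begin{cor}\label{truthcor} For each $n$ the theory $\Ztwo$ proves $\forall k\ge2\:\Int(n,k)$, $\Vct(n)$, and $\Lrg(n)$. The proofs depend primitive recursively on $n$,
provably in $\PRA$.
\end{cor}
{\bf Proof.} For each of these principles the counterexamples are closed under initial segments. If there were arbitrarily long ones, K\"onig's lemma would give an
infinite colouring all of whose initial segments are counterexamples. But every restriction of a dominating shift dominates, so this contradicts Theorem \ref{periodicitytheo}.
Finally, $\ZFC^-$ is conservative over $\Ztwo$ for arithmetical sentences by an explicit interpretation, see Chapter VII of \cite{Simpson}.
\qed

\begin{rmk} Transitivity cannot be dropped. Let $c(1,2):=2$, let $c(x,x+1):=1$ for $x\ge2$, and give all other pairs colour $0$. Then the only dominating maps on at least
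two points are the identities.
\end{rmk}

\section{Copying process}\label{processsec}

In this section we argue in $\PRA$. We assume that $q\ge1$ and that $\CA{q}$ proves a false $\Sigma_1$-sentence, and we construct arbitrarily long runs of diagrams.
The process guesses truth values and retracts refuted guesses, as in the substitution method of Hilbert and Ackermann \cite{Ackermann} and in Coquand's game semantics
\cite{Coquand}. Expansion serves two purposes: at level $1$ it saves the current situation for a later retraction, and at higher levels it supplies witnesses for reflection.

\subsection{Elimination of comprehension}

We use the language of \cite{Simpson}, in which equality is primitive for numbers only. The {\it depth} of a formula is the maximal number of nested set quantifiers in it.

\begin{lem}\label{inductionlem} There are a finite set $U$ of true universal first order sentences and finitely many comprehension axioms
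$\forall\vec u\,\exists Y\,\forall t\,(t\in Y\leftrightarrow\phi(t,\vec u))$, with each $\phi$ of depth at most $q$, that together are logically contradictory.
\end{lem}
{\bf Proof.} By the MRDP theorem, which is provable in elementary arithmetic \cite{GD}, we may assume that the false theorem is existential. Let $U$ consist of its negation,
the basic axioms of arithmetic, and $0+1=1$. Comprehension of depth $1$ yields the least set $X$ that contains $0$ and is closed under successor.
Comprehension of depth $0$ shows that $X$ satisfies the induction axiom and is closed under addition and multiplication. We relativize all number quantifiers in the given proof
to the parameter $X$. This does not change depths.
\qed

We write all formulas using atoms and the single connective
\begin{equation}\label{connectiveeq}\psi(\vec u)\;\equiv\;\neg\exists v\,(\chi_0\vee\chi_1),\end{equation}
where $v$ is a variable of either sort. Vacuous number quantifiers give the Boolean operations, so depths are unchanged. We may assume that the comprehension formulas $\phi$
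of Lemma \ref{inductionlem} are non-atomic. Let $\Phi$ be the set of their subformulas, let $|\psi|$ be the height of $\psi$, where atoms have height $0$,
and let $s$ be the maximal height in $\Phi$.

We add relation symbols $X\lhd Y$ and $C_0(Y),\ldots,C_q(Y)$, a symbol $D_\phi(Y,\vec u)$ for each comprehension formula $\phi$, and a symbol $T_\psi(Y,\vec u)$ for each
non-atomic $\psi(\vec u)\in\Phi$. We write $\psi^Y$ for $T_\psi(Y,\vec u)$, and for $\psi$ itself if $\psi$ is atomic. The intended meaning is $\psi$ with set quantifiers restricted
to the $\lhd$-predecessors of $Y$. By $\vec u\lhd Y$ we mean the conjunction of all $X\lhd Y$ for set variables $X$ in $\vec u$. For number variables the condition is empty.

\begin{defi} The theory $\mathcal{S}$ has the following axioms, where $\psi\in\Phi$ is as in (\ref{connectiveeq}).
\begin{itemize}
\item[(S1)] The sentences of $U$, written as implications from conjunctions of atoms to disjunctions of atoms, and the equality axioms for numbers.
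\item[(S2)] $D_\phi(Y,\vec u)\wedge t\in Y\to\phi^Y(t,\vec u)$ and $D_\phi(Y,\vec u)\wedge\phi^Y(t,\vec u)\to t\in Y$.
\item[(S3)] $\exists Y\,(\vec u,\vec X\lhd Y\wedge C_0(Y)\wedge\ldots\wedge C_q(Y)\wedge D_\phi(Y,\vec u))$, for any list $\vec X$ of set variables.
\item[(S4)] $\vec u\lhd Y\to\psi^Y\vee\exists v\,(v\lhd Y\wedge\chi_0^Y)\vee\exists v\,(v\lhd Y\wedge\chi_1^Y)$.
\item[(S5)] $\psi^Y\wedge v\lhd Y\wedge\chi_i^Y\to\bot$, for $i=0,1$.
\item[(S6)] $C_{j+1}(Y)\wedge\vec u\lhd Y\wedge\Theta(Z,W,\vec u)\to\exists Z'\,\exists W'\,(W'\lhd Y\wedge\Theta(Z',W',\vec u))$, where $j<q$,
\[\Theta(Z,W,\vec u)\;:\equiv\;C_j(Z)\wedge W,\vec u\lhd Z\wedge\chi^Z,\]
and $\chi\in\Phi$ has its free variables among $W,\vec u$.
\end{itemize}
\end{defi}

\begin{lem} The theory $\mathcal{S}$ is inconsistent.
\end{lem}
{\bf Proof.} We show by induction on $\psi(\vec u)\in\Phi$ that, if $\psi$ has depth at most $j\le q$, then $\mathcal{S}$ proves
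\[C_j(Y)\wedge\vec u\lhd Y\to(\psi^Y\leftrightarrow\psi).\]
This is trivial for atoms. Let $\psi$ be as in (\ref{connectiveeq}) and assume the premises. By (S4), (S5), and the i.h., $\psi^Y$ holds if and only if no $v\lhd Y$ satisfies
$\chi_0\vee\chi_1$. If $v$ is a number variable, we are done. Otherwise $j\ge1$ and both $\chi_i$ have depth at most $j-1$. Suppose that $\chi_i(W,\vec u)$ holds.
By (S3) there is $Z$ with $C_{j-1}(Z)$ and $W,\vec u\lhd Z$, and the i.h.\ gives $\chi_i^Z$. By (S6) and the i.h.\ there is $W'\lhd Y$ such that $\chi_i(W',\vec u)$, as required.

Now (S3) and (S2) yield the comprehension axioms of Lemma \ref{inductionlem}.
\qed

All axioms of $\mathcal{S}$ are coherent: a conjunction of atoms implies a disjunction of existentially quantified conjunctions of atoms. They also provide elements of both sorts.
An inconsistent theory of this kind has a {\it refutation tree}, see \cite{CLR,Negri}. This is a consequence of cut elimination, so it is available in $\PRA$.
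A refutation tree is finite, and each node $\nu$ carries a finite set of variables and a finite set $\Gamma_\nu$ of atoms in them. Both sets are empty at the root.
Each node applies an instance of an axiom, in its own variables, whose premises belong to $\Gamma_\nu$. It has one child for each disjunct of the conclusion.
The child adds fresh variables for the existential quantifiers and adds the atoms of that disjunct. In particular, the leaves apply axioms with conclusion $\bot$.

We fix such a tree and set $\rho(\nu):=(s+2)(1+\mathrm{ht}(\nu))$, where $\mathrm{ht}(\nu)$ is the height of the subtree at $\nu$. Thus $\rho(\nu)\ge s+2$, and
$\rho(\nu')\le\rho(\nu)-s-2$ for each child $\nu'$ of $\nu$.

\subsection{States}

We consider diagrams with $n\ge q+1$ in which some positions carry labels. A {\it value} is either a natural number or a position, the two kinds being kept distinct.
Labels mention only earlier positions, and there are two kinds of labelled positions.
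\begin{itemize}
\item A {\it set point} has a label $(\phi,\vec d)$, where $\vec d$ lists values for the parameters of the comprehension formula $\phi$.
\item A {\it gate} has a name $(z,i)$, where $z$ is a position and $1\le i\le s$, and a finite list of {\it records} $(\psi,\vec d;w,\nu,h)$.
Here $\vec d$ lists values for the free variables of $\psi$, $w$ is a position, $\nu$ is a node, and $h$ assigns values to the variables of $\nu$.
\end{itemize}
A record expresses the guess $\psi^z(\vec d)$ and says where to resume if the guess is refuted.

The {\it path} of $y$ is $A_1(y)$. It is {\it regular} if its labelled points, in increasing order, split into groups, each consisting of a set point $z$ followed by gates
named $(z,1),\ldots,(z,s)$. In this case we define a structure $\Str(y)$. Its numbers are the standard ones, its sets are the set points on the path, and
\begin{align*}
x\lhd z\;&:\Leftrightarrow\;x<z,\\
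C_j(z)\;&:\Leftrightarrow\;z<_{j+1}y,\\
D_\phi(z,\vec d)\;&:\Leftrightarrow\;z\mbox{ has label }(\phi,\vec d),\\
T_\psi(z,\vec d)\;&:\Leftrightarrow\;\mbox{the gate $(z,|\psi|)$ on the path has a record beginning with }\psi,\vec d,\\
t\in z\;&:\Leftrightarrow\;\phi^z(t,\vec d),\mbox{ where $(\phi,\vec d)$ is the label of $z$.}
\end{align*}
Every such structure satisfies (S2) by definition, and it satisfies (S1) because $U$ is true.

\begin{defi}\label{statedefi} $\mbox{ }$
\begin{enumerate}
\item A triple $(y,\nu,h)$ is a {\it task with reserve $r$} if the path of $y$ is regular, $h$ is an assignment in $\Str(y)$ that satisfies $\Gamma_\nu$,
the positions $y-r,\ldots,y$ are unlabelled and greater than $1$, and $p_j(x)=x-1$ for all $x\in(y-r,y]$ and $j\le q+1$.
\item A record $(\psi,\vec d;w,\nu,h)$ at a gate $g$ named $(z,i)$ is {\it valid} if
\begin{enumerate}
\item $(w,\nu,h)$ is a task with reserve $\rho(\nu)-1$,
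\item $|\psi|=i$, and $\nu$ applies an instance of (S4) whose first disjunct becomes $T_\psi(z,\vec d)$ under $h$,
\item $w<g$, and the path of $g$ is contained in the path of $w$.
\end{enumerate}
\item A {\it state} is a labelled diagram, of length $b$ say, in which all records are valid, together with a task $(b,\nu,h)$ with reserve $\rho(\nu)$.
\end{enumerate}
\end{defi}

In a valid record the positions among $\vec d$ are below $z$, by the premise of (S4). Validity of a record at $g$ depends only on the labelled diagram up to $g$.
Adding a record keeps true atoms true, so it preserves all tasks and the validity of all other records.

We expand a state of length $b$ at $(a,m)$ in two situations only: either $m=1$ and $a$ is a gate, or $m\ge2$ and $a$ is a set point.
Let $\si:=\si_{ab}$ act on positions and leave numbers unchanged. The positions below $b$ keep their labels, and for $x\in[a,b)$ the position $\si x$ receives the
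$\si$-image of the label of $x$.

\begin{lem}\label{copylem} After such an expansion all records are valid. If $(y,\nu,h)$ was a task with reserve $r$ and $y<b$, then both $(y,\nu,h)$ and
$(\si y,\nu,\si h)$ are now tasks with reserve $r$.
\end{lem}
{\bf Proof.} Nothing changes below $b$, and $\si$ fixes all labels below $a$. So consider a task at $y\ge a$. By (\ref{ancestoreq}) the path of $\si y$ is the $\si$-image of the
path of $y$, enlarged by $A_1(b)\cap[a,b)$ if $m\ge2$ and $a\le_1y$. In the latter case $a$ is a set point, so complete groups are inserted in front of the set point $\si a$.
The path of $\si y$ is therefore regular. As $\si$ preserves $<$, all $<_j$, and labels, it is a homomorphism from $\Str(y)$ to $\Str(\si y)$. The reserve does not contain the
labelled point $a$, so it is translated as a whole.

Now consider a record with position $w$ at a gate $g\ge a$. Its copy at $\si g$ satisfies (a) by what we have just shown, and it clearly satisfies (b).
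If the path of $\si g$ contains the inserted part, then $a$ is a set point and $a\le_1g$. So $a$ lies on the path of $g$, hence on that of $w$, and the path of $\si w$ contains
the inserted part as well. This gives (c).
\qed

\begin{lem}[Main Lemma]\label{mainlem} From any state with diagram $P$ we can compute a state with a diagram $P'$ such that $P\to P'$.
\end{lem}
{\bf Proof.} Let $(b,\nu,h)$ be the task of the state. The conditions on the reserve give $\Str(b-1)=\Str(b)$, so $(b-1,\nu,h)$ is a task with reserve $\rho(\nu)-1$.
We distinguish cases according to the axiom applied at $\nu$. Its premises hold in $\Str(b)$ under $h$. In each case the new task will have at least the required reserve,
by the choice of $\rho$.
\\[2mm]
{\bf Case 1:} (S1) or (S2). The axiom is true in $\Str(b)$, so $h$ satisfies $\Gamma_{\nu'}$ for some child $\nu'$. We delete position $b$ and continue with $(b-1,\nu',h)$.
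\\[2mm]
{\bf Case 2:} (S3). Let $\vec d$ be the values of $\vec u$ and let $z:=b-\rho(\nu)$. We make $z$ a set point with label $(\phi,\vec d)$, and we make $z+1,\ldots,z+s$ gates
named $(z,1),\ldots,(z,s)$ without records. Then we delete position $b$. All old labels lie below $z$, so all records remain valid. Since $z$ is the largest set point and
$z<_{q+1}b-1$, it witnesses (S3) in $\Str(b-1)$. We continue at $b-1$ with the child of $\nu$ and the remaining reserve $\rho(\nu)-s-2$.
\\[2mm]
{\bf Case 3:} (S4). Let $T_\psi(z,\vec d)$ be the first disjunct under $h$, and let $g$ be the gate $(z,|\psi|)$ on the path of $b$. We expand at $(g,1)$. The shift $\si$ fixes
$z$ and $\vec d$. To the gate $\si g=b$ we add the record
\[(\psi,\vec d;\,b-1,\nu,h).\]
By (\ref{ancestoreq}) the path of $\si g$ equals that of $g$, which is contained in the path of $b-1$. So the record is valid. The gate $\si g$ lies on the path of the new last
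position $\si(b-1)$. By Lemma \ref{copylem} we can therefore continue with $(\si(b-1),\nu',\si h)$, where $\nu'$ is the child for the first disjunct.
\\[2mm]
{\bf Case 4:} (S5). Let the premises under $h$ be $T_\psi(z,\vec d)$, $d'\lhd z$, and $\chi_i^z(d',\vec d)$. Then the gate $g$ named $(z,|\psi|)$ on the path of $b$ has a record
$(\psi,\vec d;w,\nu^*,h^*)$. All positions among $d',\vec d$ are below $z$, so they lie on the path of $g$, as does $z$.

The truth of $\chi_i^z(d',\vec d)$ is witnessed on the path of $g$ as well. If $\chi_i$ is non-atomic, the witness is a record at the gate $(z,|\chi_i|)$. If it is a membership
atom, the witness lies in the group of a set point below $z$. Arithmetical atoms need no witness. By condition (c) of validity, $d'\lhd z$ and $\chi_i^z(d',\vec d)$
therefore hold in $\Str(w)$. We delete all positions after $w$ and continue at $w$ with the child of $\nu^*$ that belongs to $\chi_i$, extending $h^*$ by the value $d'$.
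\\[2mm]
{\bf Case 5:} (S6). Let $a,z,x,\vec d$ be the values of $Y,Z,W,\vec u$. The premise $C_{j+1}(a)$ says that $a<_{j+2}b$. We expand at $(a,j+2)$ and let $b':=\si(b-1)$ be the new
last position. By Lemma \ref{copylem}, $(b',\nu,\si h)$ is a task. Under $\si h$ the value of $Y$ is $\si a=b$. The values $\vec d$ are unchanged, since $\vec d\lhd a$.

We have $a<_{j+1}b-1$. So by (\ref{ancestoreq}) the old sets $A_1(b)$ and $A_{j+1}(b)$ are contained in $A'_1(b')$ and $A'_{j+1}(b')$, respectively. Hence $\Theta(z,x,\vec d)$ holds
in $\Str(b')$ for the {\it unshifted} positions $z$ and $x$. Moreover $x<b=\si a$. We continue at $b'$ with the child of $\nu$, extending $\si h$ by $Z'\mapsto z$ and $W'\mapsto x$.
\qed

\subsection{Independence}

\begin{theo}\label{maintheo} The following statements are true, and they are equivalent over $\PRA$.
\begin{enumerate}
\item $\forall n\:\Int(n,2)$, the principle (\ref{principle}).
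\item $\forall n\:\forall k\ge2\:\Int(n,k)$.
\item $\forall n\:\Vct(n)$.
\item $\forall n\:\Lrg(n)$.
\item $\Ztwo$ is $1$-consistent.
\end{enumerate}
Moreover, for each $q\ge1$ the statement $\forall k\ge2\:\Int(q+1,k)$ is provable in $\Ztwo$ and implies over $\PRA$ that $\CA{q}$ is $1$-consistent.
\end{theo}
{\bf Proof.} The instances of statements 1 to 4 are $\Sigma_1$-sentences, and they are provable in $\Ztwo$ by Corollary \ref{truthcor}. So statement 5, which is a theorem of $\ZFC$,
implies the others. Clearly 2 implies 1, and 1 implies 3.

Suppose that 5 fails. Then some $\CA{q}$ with $q\ge1$ proves a false $\Sigma_1$-sentence. Let $\nu_0$ be the root of the refutation tree, and let $L:=\rho(\nu_0)+2$ and $M:=L+q+1$.
The unlabelled staircase $E_M$ of length $L$, with the task $(L,\nu_0,\emptyset)$, is a state. Being a state is a primitive recursive property, and the construction in
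Lemma \ref{mainlem} is primitive recursive. By induction we obtain arbitrarily long runs starting from $E_M$. By Corollary \ref{runcor} both $\Vct(M)$ and $\Lrg(M)$ fail.
Thus each of 3 and 4 implies 5.

For the last claim we start instead from the chain of length $L$ and colour $q+1$, and conclude that $\Int(q+1,L)$ fails. Provability in $\Ztwo$ is part of Corollary \ref{truthcor}.
\qed

\begin{cor} Principle (\ref{principle}) is not provable in $\Ztwo$, even with the help of all true $\Pi_1$-sentences. The least witness $N$ of $\Int(n,2)$ is a computable
function of $n$ that is not bounded by any provably total function of $\Ztwo$.
\end{cor}
{\bf Proof.} If $\pi$ is a true $\Pi_1$-sentence and $\Ztwo+\pi$ proves the $1$-consistency of $\Ztwo$, then it proves its own consistency, contrary to G\"odel's theorem.
If $f$ is provably total and bounds the least witness, this is expressed by a true $\Pi_1$-sentence, which together with $\Ztwo$ yields the principle.
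\qed

\section{Conclusion and outlook}

Finite Ramsey theorems are known at the strength of Peano arithmetic \cite{PH}, of $\mathrm{ATR}_0$ \cite{FMS}, and of $\CA{1}$ \cite{Shelah}. Recent Goodstein principles reach
Kripke--Platek set theory \cite{FDW}, $\mathrm{ID}_2$ \cite{GW}, and $\CA{1}$ \cite{Wilken}. Friedman's finite propositions \cite{Friedman} go beyond $\ZFC$ itself. They concern
systems that assign functions to all finite sets subject to a monotonicity condition, and their proofs need large cardinals. For $\Ztwo$ there is Arai's ordinal analysis \cite{Arai},
which is based on an elaborate notation system. A connection between Bashicu matrices and $\Ztwo$ was anticipated in \cite{Hunter}, where their well-foundedness is proved.
We know of no earlier Ramsey-type statement that is equivalent to the $1$-consistency of $\Ztwo$.

Principle (\ref{principle}) concerns a single finite colouring of pairs and has no largeness or growth condition. In this respect it resembles the classical unavoidable
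regularities in words, such as Shirshov's lemma, see \cite{Lothaire}. We have not determined the exact strength of $\forall k\,\Int(n,k)$ for fixed $n$.
It would also be interesting to find a notion of transitivity for colourings of longer tuples under which Theorem \ref{periodicitytheo} survives, and to see which set theories
the resulting principles reach.

\end{document}
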